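\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\A{\mathcal{A}}
\def\Lev{\mathcal{L}}
\def\bZ{\mathbf{Z}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}

\begin{document}

\title{Brunet--Derrida-type limit theorems\\ for general noisy pulled fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a branching random walk on the line whose local density is kept of order $N$ by an essentially arbitrary regulation mechanism. The regulation may be nonmonotone, nonlocal, cooperative at low density, and dependent on the past. Our main assumption is that the invasion is pulled, which we express as a Liouville property of the deterministic equation. In this generality we prove predictions of Brunet, Derrida, Mueller, and Munier. On the time scale $\log^3 N$, the front has speed $c-\pi^2\sigma^2/(2(\log N+3\log\log N)^2)$ up to $O(\log^{-3}N)$, its fluctuations are those of an explicit L\'evy process, and its genealogy converges to the Bolthausen--Sznitman coalescent. We use no comparison principle, no KPP condition, and no stability of a travelling wave. For monotone monostable equations, our hypothesis holds exactly in the pulled regime. The proofs show that a pulled nonlinearity acts on the leading edge as an absorbing boundary.
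\end{abstract}

\section{Introduction and main results}

We study a population that invades the real line in discrete generations. Fix $m>1$ and a Lipschitz probability density $k$ with mean zero and compact support, and let $N$ be large. If $\mathcal N_t$ is the set of positions of generation $t$, the density of seeds for the next generation is
\[
u_{t+1}(x)=\frac mN\sum_{x'\in\mathcal N_t}k(x-x').
\]
Given the past, the individuals $x'\in\mathcal N_t$ have children at the points of independent Poisson processes with intensities $m\,k(x-x')G_{t+1}(x)\,dx$. Thus $\mathcal N_t$ is conditionally Poisson with intensity $NG_tu_t$. The same rule defines $\mathcal N_0$, where $u_0\ge0$ is a fixed nonzero continuous function with compact support in $(-\infty,0]$.

The factor $G_t$ describes the regulation. It can be any random function that is determined before generation $t$ is born, provided that for some constants $K\ge \max(1,\sup u_0)$ and $r$ not depending on $N$,
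\begin{equation}\label{A}
G_t\le K,\qquad mG_tu_t\le K,\qquad |\log G_t(x)|\le K\sum_{s\le t}\ \sup_{|x'-x|\le r}u_s(x').
\end{equation}
In words, the density stays bounded, and the regulation is weak where few individuals have lived.

When $G\equiv1$, the population is a branching random walk. Let $\Lambda(\lambda)=\log(m\int e^{\lambda x}k(x)\,dx)$. We choose the unit of length so that $\Lambda(\lambda)/\lambda$ is minimal over $\lambda>0$ at $\lambda=1$, and put
\[
c=\Lambda(1)=\Lambda'(1)>0,\qquad \sigma^2=\Lambda''(1),\qquad \gamma=\pi^2\sigma^2 .
\]
The branching random walk spreads at speed $c$. A front is said to be pulled when it is driven by its nearly empty leading edge, and therefore inherits this speed.

Brunet and Derrida \cite{bd} predicted that a finite value of $N$ slows such a front by $\gamma/(2\log^2N)$. With Mueller and Munier \cite{bdmm1,bdmm2}, they then predicted that $\log N$ should be replaced by $\log N+3\log\log N$, that the front fluctuates like a particular L\'evy process on the time scale $\log^3N$, and that the genealogy on that scale is the Bolthausen--Sznitman coalescent \cite{bs}. These predictions are meant to apply to every pulled front, regardless of the nonlinearity.

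They have been confirmed in part for particular models. The first correction to the speed was obtained by Mueller, Mytnik, and Quastel \cite{mmq} for the noisy Fisher--KPP equation, and by B\'erard and Gou\'er\'e \cite{bg} for branching random walk with selection. Maillard \cite{maillard} proved the L\'evy limit for $N$-particle branching Brownian motion from a prepared initial state. The coalescent was derived by Berestycki, Berestycki, and Schweinsberg \cite{bbs} for near-critical branching Brownian motion with absorption, and by Schweinsberg \cite{sch} for a model of adaptation. Maillard and Schweinsberg \cite{ms} developed the method of \cite{bbs} further to obtain Yaglom-type theorems for Kesten's critical process \cite{kesten}. For pushed fronts, which behave differently, see \cite{ep,efhp,st}.

The results on spatial pulled fronts just mentioned rely on independence between particles or on an order-preserving coupling. They also concern models in which the interaction can only reduce growth, which is the KPP condition. There are several reasons to remove these restrictions.
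\begin{enumerate}
\item Many standard forms of regulation do not preserve order. Examples are the Ricker model $G_t=e^{-u_t}$, which can be chaotic, and nonlocal competition, which can create patterns.
\item Individuals often cooperate at low density. The work of Birzu, Hallatschek, and Korolev \cite{bhk1,bhk2} indicates that the predictions persist until cooperation makes the front pushed. In this range, the population is not dominated by the branching random walk.
\item In epidemics, and whenever a resource is consumed, the regulation depends on the past.
\item One motivation for \cite{bbs,ms} is the belief that absorption is a faithful caricature of a pulled nonlinearity. A general theorem should explain why this is so.
\end{enumerate}

\subsection{Some notation}

Let $L$ be the larger solution of $e^L=NL^3$, so that $L=\log N+3\log\log N+o(1)$. Put
\[
\eps=\frac{\gamma}{2L^2},\qquad c_N=c-\eps,\qquad \ell=\frac L{10}.
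\]
We write $\F_t$ for the information available just before generation $t$ is born, which includes $u_t$ and $G_t$. The position of the front at level $h$ is $R_t(h)=\sup\{x:u_t(x)\ge h\}$. Limits are taken as $N\to\infty$ unless stated otherwise, and $\Rightarrow$ is convergence in law. Inequalities are asserted only for large $N$. The value of the constant $C$ can vary, while numbered constants are fixed.

\subsection{Pulled fronts}

What is known about the regulation is recorded by two continuous functionals $0\le g^-\le g^+\le K$, defined on the nonnegative functions in $C([-r,r])$ and not depending on $N$, such that
\begin{equation}\label{env}
g^-(u_t(x+\cdot))\le G_t(x)\le g^+(u_t(x+\cdot)).
\end{equation}
If $G_t$ is a function of the current density, we take $g^-=g^+$. If we only know the KPP condition $G_t\le1$, we take $g^-=0$ and $g^+=1$.

An \emph{ancient solution} is a deterministic sequence $(u_t,G_t)_{t\le0}$ with $0\le u_t\le K$ that satisfies \eqref{env} almost everywhere, and
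\begin{equation}\label{det}
u_{t+1}=m\,k*(G_tu_t).
\end{equation}
It is a \emph{critical front} if $e^yu_t(ct+y)-y$ is bounded over $t\le0$ and $y\ge0$. A \emph{neutral fraction} of an ancient solution is a sequence $0\le w_t\le u_t$ with $w_{t+1}=m\,k*(G_tw_t)$. A sequence $(w_t)$ is \emph{steep} if $e^yw_t(ct+y)$ is bounded over $t\le0$ and $y\in\R$. We use the following hypotheses.
\begin{description}
\item[(P1)] Every steep ancient solution is zero.
\item[(P2)] Every steep neutral fraction of a critical front is zero.
\item[(U)] We have $g^-=g^+$, and there is at most one critical front.
\end{description}

Hypothesis (P1) says that the bulk cannot keep up with the speed $c$ without help from the leading edge. It is a version of the criterion used in physics \cite{vs}, for which \cite{as} gives a spectral formulation. A pushed wave is a steep ancient solution, and so is the wave at the transition between pushed and pulled fronts. Different corrections are predicted in those cases \cite{bhk1,derrida}. Hypothesis (P2) adapts the definition of a pulled front given by Garnier, Giletti, Hamel, and Roques \cite{gghr}.

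Proposition \ref{criteria} below verifies these hypotheses. In particular, (P1) and (P2) hold for every regulation with $G_t\le1$. For a monotone monostable equation, all three hold exactly when there is a wave of speed $c$ with the pulled tail $ye^{-y}$, however strong the cooperation.

\subsection{The position of the front}

Let $\Lev$ be the centered L\'evy process with
\begin{equation}\label{levy}
\log\E[e^{i\xi\Lev(1)}]=\Psi(\xi)=\gamma\int_0^\infty\Big((1+s)^{i\xi}-1-i\xi\log(1+s)\Big)\frac{ds}{s^2}.
\end{equation}
For $n\ge2$, the $n$th cumulant of $\Lev(1)$ is $\gamma\, n!\sum_{j\ge1} j^{-n}$, as predicted in \cite{bdmm1}.

\begin{theorem}\label{position}
Assume (P1). Let $h_N\to0$ with $h_N\ge N^{-1/20}$, and put
\[
\tilde R_N(s)=R_{\lfloor sL^3\rfloor}(h_N)-c_N\lfloor sL^3\rfloor .
\]
There is a constant $C_*$ such that, for all $0<s_0<\dots<s_l$, there are random variables $D_{N,i}$ with $|D_{N,i}|\le C_*(s_i-s_{i-1})$ and
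\[
\big(\tilde R_N(s_i)-\tilde R_N(s_{i-1})-D_{N,i}\big)_{1\le i\le l}\Rightarrow\big(\Lev(s_i)-\Lev(s_{i-1})\big)_{1\le i\le l}.
\]
If (U) also holds, one can take $D_{N,i}=\beta_*(s_i-s_{i-1})$ for a constant $\beta_*$.
\end{theorem}

Thus the details of the regulation change the speed by at most $C_*L^{-3}$. They also have only a bounded effect on the shape of the leading edge.

\begin{theorem}\label{shape}
Assume (P1). There is a constant $C_2$ with the following property. For $s>0$ and $t=\lfloor sL^3\rfloor$, there are random points $x_N$ such that for every $\eta>0$, with probability tending to one,
\[
\big|e^yu_{t-i}(x_N-c_Ni+y)-\pi L\sin(\pi y/L)\big|\le C_2+\eta y\qquad\text{for }0\le y\le\ell,\ 0\le i\le L^2 .
\]
\end{theorem}

\subsection{The genealogy}

The Bolthausen--Sznitman coalescent $\Pi$ is the Markov chain on partitions of $\{1,\dots,\nu\}$, started from singletons, in which any given $i\ge2$ out of $b$ blocks merge at rate $\int_0^1x^{i-2}(1-x)^{b-i}\,dx$.

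\begin{theorem}\label{genealogy}
Assume (P1) and (P2). Fix a sufficiently small $h>0$, and fix $d\ge0$, $T>0$, and $\nu\ge2$. In generation $t=\lfloor TL^3\rfloor$, sample $\nu$ individuals uniformly from those to the right of $R_t(h)-d$. Let $\Pi_N(s)$ be the partition of the sample according to its ancestors in generation $\lfloor(T-s)L^3\rfloor$. Then the finite-dimensional distributions of $(\Pi_N(s),0<s<T)$ converge to those of $(\Pi(\gamma s),0<s<T)$.
\end{theorem}

Hypothesis (U) is not needed here. For example, among the regulations satisfying \eqref{A} and $G_t\le1$, even one chosen by an adversary who sees the whole past gives this genealogy.

\begin{remark}
Our results concern the time scale $\log^3N$ and finite-dimensional distributions. We do not treat the limit $t\to\infty$ for fixed $N$, and without (U) we only bound the drift of order $L^{-3}$. Poisson reproduction and bounded dispersal are used throughout the proofs.
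\end{remark}

\section{Tools, heuristics, and further results}

This section gives criteria for our hypotheses, explains why an absorbing boundary appears, and states the three propositions from which the theorems follow.

\subsection{Criteria for a front to be pulled}

We call the regulation \emph{local} if $mG_tu_t=F(u_t)$ for a function $F$ with $F(0)=0$ and $F'(0)=m$. Then \eqref{det} is the integrodifference equation $u_{t+1}=k*F(u_t)$.

\begin{proposition}\label{criteria}
The following hold.
\begin{enumerate}
\item If $g^+\le1$, then (P1) and (P2) hold.
\item There is $\delta=\delta(m,k,K,r)>0$ such that (P1) holds whenever $g^+(f)\le1+\min(\delta,K\|f\|_\infty)$.
\item If the regulation is local and $F$ is $m$-Lipschitz, then (P1), (P2), and (U) hold.
\item Suppose that $k$ is even and the regulation is local. Suppose that $F$ is $C^2$ with $F'>0$, $F'(1)<1$, $F(u)>u$ on $(0,1)$, and $F(u)<u$ on $(1,\infty)$. Then the following are equivalent, and they imply (P2) and (U):
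\begin{enumerate}
\item hypothesis (P1);
\item the conclusion of Theorem \ref{shape};
\item equation \eqref{det} has a bounded nonnegative solution $\phi(x-ct)$ with $\phi(y)\sim ye^{-y}$ as $y\to\infty$.
\end{enumerate}
\end{enumerate}
\end{proposition}

Part 1 covers delayed and nonlocal competition, such as $G_t=\exp(-u_t-\chi*u_{t-1})$ for a bounded, compactly supported $\chi\ge0$. It also covers the Reed--Frost epidemic on a Poisson cloud of susceptibles of intensity $N$, for which $G_tu_t=(1-e^{-u_t})\exp(-\sum_{s<t}u_s)$. The condition in part 3, familiar from \cite{dk}, holds for the Ricker model for every $m$. Parts 2 and 4 give models that violate the KPP condition and to which all of our theorems apply.

\subsection{The connection with absorption}

Let $\zeta$ have density $me^zk(z+c)$. It has mean zero and variance $\sigma^2$. We increase $r$ so that $k$ is supported in $[-r,r]$ and $|\zeta|\le r-1$.

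A \emph{frame} is a sequence of origins $o_t=o_0+(c-\bar\eps)t$. We use \emph{fast} frames, for which $\bar\eps=\eps$, and \emph{slow} frames, for which $\bar\eps=20\eps$. In a frame, all positions at time $t$, including the argument of $G_t$, are measured from $o_t$. We put
\[
v_t(y)=e^yu_t(o_t+y),\qquad \ip fv=L^{-3}\int f(y)v(y)\,dy,
\]
\[
Qf(y)=e^{\bar\eps}\,\E f(y-\zeta-\bar\eps),\qquad Q^*f(y)=e^{\bar\eps}\,\E f(y+\zeta+\bar\eps).
\]
The operators with $\bar\eps=0$ are denoted by $P$ and $P^*$. We write $(W_n)$ for the random walk from $0$ with steps distributed as $\zeta+\bar\eps$.

We allow individuals to carry one of $q$ neutral heritable types, with $q$ bounded. Then $u_t=\sum_ju^j_t$, and given $\F_t$, the types in generation $t$ form independent Poisson processes with intensities $NG_tu_t^j$. The variable $\ip f{v^j_{t+1}}$ is the sum of $e^{y-L}Q^*f(y)$ over the positions $y$ of type $j$ in generation $t$. Therefore
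\begin{align}
\E[\ip f{v^j_{t+1}}\,|\,\F_t]&=\ip{Q^*f}{G_tv^j_t},\qquad
\mathrm{Var}(\ip f{v^j_{t+1}}\,|\,\F_t)=\ip{e^{y-L}(Q^*f)^2}{G_tv^j_t},\label{moments}\\
-\log\E[e^{-\ip f{v^j_{t+1}}}\,|\,\F_t]&=\big\langle e^{L-y}\big(1-\exp(-e^{y-L}Q^*f)\big),\,G_tv^j_t\big\rangle.\label{laplace}
\end{align}

Let $\T$ be the first $t\ge1$ at which $\sum_j\|u^j_t-m\,k*(G_{t-1}u^j_{t-1})\|_\infty>N^{-2/5}$. At a fixed point, each difference is $1/N$ times a compensated Poisson integral with bounded integrand and total intensity at most $CN$. By Bernstein's inequality, its modulus exceeds $N^{-2/5}/2q$ with conditional probability at most $2\exp(-N^{1/5}/C)$. Up to time $L^4$, the population lies in an interval of length $CL^4$. Except with exponentially small probability, it has at most $CN$ individuals in every unit interval, so the differences are $C$-Lipschitz. A union bound over a grid of mesh $1/N$ gives
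\begin{equation}\label{Trare}
\P(\T\le L^4\,|\,\F_t)\le1/N\qquad\text{on }\{t<\T\}.
\end{equation}
For $t<\T$ we have $u_t\le K+1$. For $t+1<\T$ we have, for each type and for the total,
\begin{equation}\label{noise}
|v_{t+1}-Q(G_tv_t)|\le N^{-1/20}\qquad\text{on }(-\infty,L/3].
\end{equation}

Suppose the front is near the origin. Far to its right, $G_t$ is close to $1$, and $v_t$ solves a discrete heat equation. The last individuals that matter are near $L$. If $v_t$ is of order $L$ in the middle of $[0,L]$ and of order one near $0$, then on the scale $L$ it obeys a Dirichlet condition at $0$. As for branching Brownian motion with absorption \cite{bbs,ms}, the relevant quantities are then
\begin{equation}\label{ZY}
Z^j_t=\Big\langle\frac{2L}\pi\sin\Big(\frac{\pi y}L\Big)\one_{[0,L]},\,v^j_t\Big\rangle,\qquad Z_t=\sum_jZ^j_t,\qquad Y_t=\ip1{v_t}.
\end{equation}
We write $\bZ_t=(Z^1_t,\dots,Z^q_t)$. The profile $\pi L\sin(\pi y/L)$ has $Z=1$. Because the sine vanishes at the front, the regulation changes $Z_t$ by only $O(L^{-3})$ per generation. Note also that moving the origin to the right by a bounded amount $d$ has the effect
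\begin{equation}\label{shift}
Y_t\mapsto e^{-d}Y_t,\qquad Z^j_t\mapsto e^{-d}Z^j_t+O(Y_t).
\end{equation}

\subsection{A substitute for the comparison principle}

The main difficulty is to show that $v_t$ is indeed of order one near the front. We first locate the population by means of its leading edge alone. Let $\Omega(z)=(1-z)e^z$ for $z\le0$ and $\Omega(z)=1$ for $z>0$. Define $X_t$ by
\begin{equation}\label{Xdef}
N\int\Omega(x-X_t-L)\,u_t(x)\,dx=1,
\end{equation}
with $X_t=-\infty$ if $u_t=0$. This definition plays a role similar to that of the predicted extinction time in \cite{ms}. For a constant $C_0$, put
\begin{equation}\label{bdef}
b_t=C_0+\max\Big\{(c-20\eps)t,\ \max_{s\le t}\big(X_s+(c-20\eps)(t-s)\big)\Big\}.
\end{equation}
In a fast frame, $b_t$ is a running maximum of $X_t+C_0$ that forgets the past at rate $19\eps$.

\begin{proposition}\label{barrier}
Assume (P1). If $C_0$ is large enough, then for every $M$ there is $C$ such that, for $t<\T$ and in any frame in which $b_t\le M$,
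\[
v_t(y)\le C(1+y_+)\ \text{ for }y\le\tfrac32\ell,\qquad v_t\le CL^3,\qquad |G_t-1|\le Ce^{-y/2},\qquad |G_t-1|v_t\le Ce^{-|y|/3}.
\]
\end{proposition}

The proof uses a barrier that is almost flat over a long stretch ahead of the front. The linear maximum principle prevents $v_t$ from crossing it in the leading edge. A first crossing near the front would produce a nonzero steep ancient solution in the limit. The same argument, with (P2) in place of (P1), shows that the types near the front occur in the proportions $Z^j_t/Z_t$.

\subsection{Small time steps}

Fix $C_0$ as above. The constants $C_1\ge C_0+1$ and $C_2$ will be chosen in Section \ref{momsec}. Consider a time $t<\T$, a point $x$, and the fast frame with $o_t=x$. We say that generation $t$ is \emph{$\eta$-prepared at $x$} if
\[
b_t\le C_1,\qquad Y_t\le\eta,\qquad |Z_t-1|\le\eta .
\]
Its \emph{frequencies} are $p_j=Z^j_t/Z_t$. We say that it is \emph{$\eta$-settled at $x$} if, in addition,
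\begin{align}
|v_s(y)-\pi L\sin(\pi y/L)|&\le C_2+\eta y&&\text{for }0\le y\le\ell,\ t-L^2\le s\le t,\label{S2}\\
|v^j_t(y)-p_jv_t(y)|&\le\eta(1+y_+)&&\text{for }y\le\ell\text{ and all }j.\label{S3}
\end{align}

\begin{proposition}\label{start}
Assume (P1). There are $\eta_N\to0$, a stopping time $t_0$, and an $\F_{t_0}$-measurable point $x_0$ such that, with probability tending to one, $t_0\le L^{5/2}$ and generation $t_0$ is $\eta_N$-prepared at $x_0$.
\end{proposition}

For $f\in C_b^2(\R\times\R^q)$ and a probability vector $p$, let
\[
\A f(p)=\gamma\int_0^\infty\sum_jp_j\Big[f\Big(\log(1+s),\frac{p+se_j}{1+s}\Big)-f(0,p)-\log(1+s)\,\partial_xf(0,p)\Big]\frac{ds}{s^2},
\]
where $e_j$ is the $j$th unit vector and $x$ is the first variable. This describes a single family, of type $j$ with probability $p_j$, that multiplies $Z$ by $1+s$.

\begin{proposition}\label{step}
Assume (P1), and also (P2) if $q\ge2$. There is a constant $C_*$, and for each $f\in C_b^2(\R\times\R^q)$ a function $e(\theta)$ that is $o(\theta)$ as $\theta\to0$, with the following property. Let $\theta\in(0,1)$, $n\sim\theta L^3$, and $\eta_N\to0$. For each $N$, condition on a history in which some generation $t_0\le L^4/2$ is $\eta_N$-prepared at $x_0$, with frequencies $p$. Then there are an event $E$, a random variable $\Delta$, and numbers $\beta\in[-C_*,C_*]$ and $\eta_N'\to0$, none depending on $f$, such that:
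\begin{enumerate}
\item On $E$, generation $t_0+n$ is $\eta_N'$-settled at $x_0+c_Nn+\Delta$. Call its frequencies $p'$.
\item We have
\[
\limsup_{N\to\infty}\Big(\P(E^c)+\big|\E[f(\Delta,p');E]-f(0,p)-\theta\A f(p)-\theta\beta\,\partial_xf(0,p)\big|\Big)\le e(\theta).
\]
\end{enumerate}
Under (U), one can take $\beta$ to be a constant $\beta_*$.
\end{proposition}

Since the histories are arbitrary, these estimates are uniform over them.

\subsection{The travelling wave of the branching random walk}

Following \cite{ms}, we prove Proposition \ref{step} by computing a Laplace transform over a small time step. We do not single out the individuals that cause jumps. Instead, we join a sine to the travelling wave below, and obtain a multiplicative functional that is almost a martingale. Such functionals go back to Neveu \cite{neveu}, and a related weighting of the tip was used by Hallatschek \cite{hall}.

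\begin{lemma}\label{wave}
There are $\kappa>0$ and a continuous $\psi:\R\to(0,1)$ such that $\psi(z)=e^z(-\kappa z+\varrho(z))$, with $\varrho(z)\to0$ as $z\to-\infty$, and
\begin{equation}\label{waveeq}
\psi(z)=1-\exp\big(-e^z(-\kappa z+P^*\varrho(z))\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider the branching random walk with $G\equiv1$. It has Poisson offspring and bounded, nonarithmetic displacements. By \cite[Section 1 and Theorem 2.2]{bim}, its derivative martingale has a limit $D\ge0$ with $\E[D;D\le x]=\log x+\mathrm{const}+o(1)$ and $\P(D>x)\sim1/x$ as $x\to\infty$. Hence $J(x)=\int_0^x\P(D>s)\,ds=\log x+\mathrm{const}+o(1)$. The function $\psi_0(z)=1-\E\exp(-e^zD)$ then satisfies
\[
e^{-z}\psi_0(z)=\int_0^\infty e^{-s}J(se^{-z})\,ds=-z+b+o(1)\qquad\text{as }z\to-\infty,
\]
for some $b$. Decomposing at the first generation gives $\psi_0(z)=1-\exp(-m\int k(x)\psi_0(z+x-c)\,dx)$. Take $\psi=\psi_0(\cdot+b)$ and $\kappa=e^b$.
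\end{proof}

\subsection{Organization of the paper}

Section \ref{mainsec} deduces the three theorems from Propositions \ref{barrier}, \ref{start}, and \ref{step}. Section \ref{critsec} proves Proposition \ref{criteria}. The remaining sections do not depend on these two. Section \ref{barsec} proves Proposition \ref{barrier}. Section \ref{momsec} proves Proposition \ref{start} and shows that the population is settled at a typical time. Section \ref{stepsec} proves Proposition \ref{step}.

\section{The position and the genealogy}\label{mainsec}

We divide a bounded time interval into pieces of lengths $\theta_1,\theta_2,\ldots\le\theta$, so that all the times of interest are endpoints. Let $t_i=\lfloor(\theta_1+\dots+\theta_i)L^3\rfloor$ for $i\ge1$, and take $(t_0,x_0)$ from Proposition \ref{start}. We apply Proposition \ref{step} to each $[t_{i-1},t_i]$ in turn. This gives $E_i$, $\Delta_i$, an $\F_{t_{i-1}}$-measurable $\beta_i$, and points $x_i=x_{i-1}+c_N(t_i-t_{i-1})+\Delta_i$. If the construction fails at some step, we set the undefined $\Delta_i$ and $\beta_i$ to zero.

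In this section, the \emph{double limit} means $N\to\infty$ followed by $\theta\to0$. The probability of failure is at most $\sum_ie(\theta_i)+o(1)$, which vanishes in the double limit.

\begin{proof}[Proof of Theorems \ref{position} and \ref{shape}]
Theorem \ref{shape} follows from \eqref{S2} by letting $\theta\to0$ slowly with $N$.

Suppose generation $t_i$ is $o(1)$-settled at $x_i$. By \eqref{S2}, we have $u_{t_i}(x_i+y)\sim\pi L\sin(\pi y/L)e^{-y}$ when $y\to\infty$ with $y\le\ell$. By Proposition \ref{barrier}, we have $u_{t_i}(x_i+y)\le CL^3e^{-\ell}<h_N$ for $y\ge\ell$. Hence $R_{t_i}(h_N)=x_i+y_N+o(1)$, where $y_N$ is the largest root in $[0,\ell]$ of $\pi L\sin(\pi y/L)e^{-y}=h_N$. Up to $o(1)$, the increments of $\tilde R_N$ are therefore sums of the $\Delta_i$.

Proposition \ref{step} with $q=1$ and $f=e^{i\xi x}$ shows that, as long as there has been no failure,
\[
\E\big[e^{i\xi(\Delta_j-\beta_j\theta_j)};E_j\,\big|\,\F_{t_{j-1}}\big]=e^{\theta_j\Psi(\xi)}+o(\theta_j)+o(1),
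\]
where the last term vanishes as $N\to\infty$. We condition successively, with one value of $\xi$ for each interval $[s_{i-1},s_i]$. In the double limit, the sums of $\Delta_j-\beta_j\theta_j$ over these intervals converge jointly to the increments of $\Lev$. Let $\theta\to0$ slowly with $N$, and let $D_{N,i}$ be the corresponding sum of the $\beta_j\theta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genealogy}]
Fix $0<s_1<\dots<s_l<T$ and an integer $J$. In each generation $\lfloor(T-s_i)L^3\rfloor$, give every individual an independent uniform color in $\{1,\dots,J\}$. The type of an individual is the list of colors given to its ancestors and itself. By Poisson thinning, a coloring splits each $u^j_t$ into $J$ equal parts. A prepared generation stays prepared, and each of its frequencies is split evenly.

For a word $\mathbf j=(j_1,\dots,j_\nu)$, let $f_{\mathbf j}(p)=p_{j_1}\cdots p_{j_\nu}$. Let $f^B_{\mathbf j}(p)$ be the probability of obtaining $\mathbf j$ when the coordinates in $B$ share one draw from $p$ and the others are drawn independently. The substitution $x=s/(1+s)$ gives
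\begin{equation}\label{dual}
\A f_{\mathbf j}=\gamma\sum_{B\subset\{1,\dots,\nu\},\,|B|\ge2}(f^B_{\mathbf j}-f_{\mathbf j})\int_0^1x^{|B|-2}(1-x)^{\nu-|B|}\,dx.
\end{equation}
Thus $\A$ preserves the polynomials of degree at most $\nu$. By Proposition \ref{step}, the expectations of these polynomials follow the Euler scheme for $\A$ between colorings, with an error $o(\theta_i)$ at step $i$. In the double limit, they evolve by the semigroup $e^{s\A}$. By \eqref{dual}, which is the usual moment duality \cite{blg}, $e^{s\A}f_{\mathbf j}(p)$ is the probability of obtaining $\mathbf j$ when each block of $\Pi(\gamma s)$ receives an independent draw from $p$.

Now suppose the sampled generation is $o(1)$-settled at $x$, with frequencies $p$. If $h$ is small, \eqref{S2} and Proposition \ref{barrier} show that $R_t(h)-x$ is bounded. They also show that the integral of $G_tu_t$ over $[R_t(h)-d,\infty)$ is bounded below. Given $\F_t$, the types of the individuals in this half-line are independent, and the probability of type $j$ is the ratio of the integrals of $G_tu^j_t$ and $G_tu_t$. By \eqref{S3}, this ratio is $p_j+o(1)$.

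Consequently, the colors of the sample converge in law to those obtained by coloring the blocks of $\Pi(\gamma s_1),\dots,\Pi(\gamma s_l)$ independently and uniformly. Both for finite $N$ and in the limit, the partitions by color agree with the ancestral partitions except with probability at most $l\nu^2/J$. Letting $J\to\infty$ completes the proof.
\end{proof}

\section{Verifying that a front is pulled}\label{critsec}

We now prove Proposition \ref{criteria}. In this section, positions at time $t$ are measured from $ct$, and $v_t=e^yu_t$, so that $v_{t+1}=P(G_tv_t)$. We use the following maximum principle. If $(d_t)_{t\le0}$ is bounded on $[-a-r,\infty)$ and $d_{t+1}\le Pd_t$ on $(-a,\infty)$, then
\begin{equation}\label{maxp}
\sup_{t\le0,\ y>-a}d_t(y)\le\sup_{t\le0,\ -a-r\le y\le-a}d_t(y).
\end{equation}
This follows by optional stopping, since a centered random walk eventually falls below $-a$.

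\begin{proof}[Proof of parts 1 and 3]
If $G\le1$ and $w$ is a steep neutral fraction of any ancient solution, then $d=e^yw$ is bounded and $d_{t+1}\le Pd_t$. Since $d\le Ke^y$, letting $a\to\infty$ in \eqref{maxp} gives $w=0$. This proves (P2), and taking $w=u$ proves (P1).

If $F$ is $m$-Lipschitz, then $G\le1$. For two critical fronts, $d=|v-v'|$ is bounded and satisfies $d_{t+1}\le Pd_t$, so it vanishes for the same reason.
\end{proof}

\begin{proof}[Proof of part 2]
Translate a nonzero steep ancient solution so that $\sup v=1$. Then
\[
v_{t+1}\le Pv_t+\min(\delta,Ke^{2r-y}).
\]
Choose $a$ with $Ke^{-a}=1/4$, and let $B(y)=(2-e^{-(y+a+r)/4})/4$. Because $\E e^{\zeta/4}>1$, the function $B-PB$ is a positive multiple of $e^{-y/4}$. It therefore exceeds $\min(\delta,Ke^{2r-y})$ if $\delta$ is small. Applying \eqref{maxp} to $v-B$ gives $v\le1/2$ everywhere, a contradiction.
\end{proof}

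\begin{proof}[Proof of part 4]
Ancient solutions are at most $1$, because $\sup u_{t+1}\le F(\sup u_t)$, and they are uniformly Lipschitz. We first prove the following claim by sliding.

\emph{Let $u$ and $u'$ be ancient solutions. Suppose that, uniformly in $t$ as $y\to\infty$, we have $v'_t(y)/y\to A'\in(0,\infty)$ and $\limsup v_t(y)/y<A'$. Then $u\le u'$.}

We need two facts. First, $F'$ is bounded below on $[0,1]$ and $\zeta$ takes negative values. So if the difference of two ordered ancient solutions is bounded below by a positive constant on $[y_1,y_1+r]$, uniformly in $t$, then the same holds on every interval $[y_2,y_1]$. This applies in particular to $u'-0$.

Second, $u'_t(y)\to1$ as $y\to-\infty$, uniformly in $t$. Indeed, by the spreading theorem \cite[Section 6]{wein}, the solution of $u_{t+1}=k*F(u_t)$ from continuous nonzero data in $[0,1]$ tends to $1$ locally uniformly in fixed coordinates. We apply this to a fixed bump that lies below every $u'_t$, and use $c>0$.

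Choose $y_1$ and $\vartheta<1$ so that $F'\le\vartheta$ on $[u'_t(y),1]$ whenever $y\le-y_1+r$. Put $u^a=u'(\cdot-a)$. If $u\le u^a$ on $[a-y_1,\infty)$ at all times, then $\sup(u-u^a)_+\le\vartheta\sup(u-u^a)_+$, and so $u\le u^a$ everywhere. This is the case for large $a$, since $u\le C(1+y_+)e^{-y}$, while $u'\ge C^{-1}(1+y_+)e^{-y}$ on $[-y_1,\infty)$.

Let $a_*$ be the smallest $a\ge0$ with $u\le u^a$, and suppose $a_*>0$. By the assumption on the tails, there is $y_2$ such that $u^a-u\ge e^{-y}$ on $[y_2,\infty)$ for all $a\in[0,a_*]$. By the first fact, $u^{a_*}-u$ is bounded below on $[-y_1,y_2]$. By Lipschitz continuity, $a_*$ can then be decreased. This contradiction proves the claim.

Applying the claim to small translates shows that there is at most one critical front. Since its time shifts are also critical fronts, it does not depend on $t$.

Now (a) implies (b) by Theorem \ref{shape}. If (b) holds, then \eqref{Trare} and the Arzel\`a--Ascoli theorem give a translate of a critical front, and hence (c). If (c) holds, the claim puts a steep ancient solution below every translate of $\phi$, which gives (a).

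It remains to prove (P2). If $w$ is a neutral fraction of the critical front $\phi$, then $h_t=w_t/\phi$ takes values in $[0,1]$ and
\[
h_{t+1}(y)=\int\frac{k(y+c-y')F(\phi(y'))}{\phi(y)}\,h_t(y')\,dy'.
\]
This kernel defines a Markov chain with bounded steps, whose mean step tends to $c>0$ as $y\to-\infty$. On every bounded set, it moves right by a fixed amount with probability bounded below. It therefore exceeds every level almost surely. If $w$ is steep, then $h_t(y)\le C/y$ for large $y$, and optional stopping gives $h=0$.
\end{proof}

\section{Upper bounds without a comparison principle}\label{barsec}

The arguments in this section are deterministic, and concern times before $\T$.

\subsection{The middle of the leading edge}

Suppose that $t\ge1$ and $X_t\le M$ in some frame. A parent located beyond $X_t+L+r$ would contribute $m>1$ to \eqref{Xdef}. Also, $u_t(x)\le\|k\|_\infty\int_{x-2r}^{x+2r}u_t$. Together with \eqref{Xdef}, these observations give
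\begin{equation}\label{crude}
v_t=0\text{ on }[L+M+2r,\infty),\qquad \ip{1+|L-y|}{v_t}\le C,\qquad v_t(y)\le C\int_{y-2r}^{y+2r}v_t\le CL^3,
\end{equation}
with $C$ depending on $M$. If $o_0\ge0$, then $v_0\le Ke^y\one_{y\le0}$, which is all that we need at time zero.

Every frame moves at speed at least $c/2$. Summing a geometric series in \eqref{A} therefore shows that, for $\lambda\in\{1/2,1\}$ and $a>0$,
\begin{equation}\label{Gsum}
\text{if }u_s(o_s+y)\le ae^{-\lambda y}\text{ for all }y\text{ and all }s\le t,\text{ then }|G_t(y)-1|\le Cae^{-\lambda y}.
\end{equation}

\begin{lemma}\label{interior}
Fix $a\ge0$. In a slow frame with $o_0\ge0$, suppose that $X_s\le-a$ for all $s\le t$. Then $v_s\le Ce^{-a}L$ on $[\ell/2,3\ell/2]$ for all $s\le t$, where $C$ does not depend on $a$.
\end{lemma}

\begin{proof}
By \eqref{Xdef}, we have $\int_{y\le L/2}v_s\le\Theta:=3e^{-a}L^2$. On $I=[\ell/4,2\ell]$, the bounds \eqref{crude}, \eqref{Gsum}, and \eqref{noise} give $v_s\le C\Theta$ and $|v_{s+1}-Qv_s|\le L^{-10}$. Also $v_0=0$ on $I$. Let $d(y)$ be the distance from $y$ to the complement of $I$, and let $\mu$ be the supremum of $d(y)v_s(y)$ over $y\in I$ and $s\le t$.

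Fix a small $\delta>0$. If $d=d(y)\le12r+\delta^{-1/2}$, then $dv_s(y)\le C_\delta\Theta$. Otherwise, let $n=\lceil\delta d^2\rceil$, so that $e^{n\bar\eps}\le2$. Run the walk $y-W_i$ until $i=\min(n,s)$ or $|W_i|>d/3$. By Kolmogorov's inequality, the latter happens with probability at most $C\delta$, and at the point reached, $v\le2\mu/d$. By the local limit theorem \cite[Section XV.5]{feller}, the density of $W_n$ is at most $C/\sqrt n$. Optional stopping gives
\[
v_s(y)\le\frac{C\Theta}{\sqrt\delta\,d}+\frac{C\delta\mu}d+L^{-7}.
\]
For small $\delta$, it follows that $\mu\le C_\delta\Theta+\mu/2$, which proves the lemma.
\end{proof}

\subsection{The barrier}

For $A\ge1$, let $B_A(y)=1$ for $y<0$, and
\[
B_A(y)=2-e^{-y/4}+\frac{2\ell}{\pi A}\sin\Big(\frac{\pi y}{2\ell}\Big)\qquad\text{for }0\le y\le2\ell .
\]
Then $1\le B_A\le2+y_+/A$, and $AB_A\ge1+y_+/2$ on $(-\infty,\ell+r]$.

\begin{lemma}\label{super}
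Let $c_0=(\E e^{\zeta/4}-1)/3>0$. For every $C'$ there is $y_0\ge2r$ such that, for each fixed $A\ge1$ and in either kind of frame,
\[
Q\big((1+C'e^{-y/2})B_A\big)\le(1-\eps)B_A-c_0e^{-y/4}\qquad\text{on }[y_0,\ell].
\]
\end{lemma}

\begin{proof}
Put $s(y)=(2\ell/\pi)\sin(\pi y/2\ell)$. Since $\pi/2\ell=5\pi/L$, Taylor's formula gives $Qs=(1+\bar\eps-25\eps)s+O(L^{-2})$. Also, $Qe^{-y/4}\ge(1+3c_0)e^{-y/4}$. Choose $y_0$ so that $Q(C'e^{-y/2}(2+y))\le c_0e^{-y/4}$ for $y\ge y_0$. The right side of the claimed inequality then exceeds the left side by at least
\[
c_0e^{-y/4}+4\eps s(y)/A-CL^{-2}.
\]
This is positive, because of the first term when $y\le\log L$ and the second term otherwise.
\end{proof}

The next lemma is the only place where (P1) and (P2) enter the proofs of the theorems.

\begin{lemma}\label{compact}
Let $C',y_0,\eta>0$. There is an integer $A$ such that the following holds for large $N$, in any frame, when $A\le t<\T$. Suppose that $0\le w_s\le v_s$ for $t-A\le s\le t$, and that for $t-A\le s<t$,
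\[
w_s\le C'\quad\text{and}\quad|w_{s+1}-Q(G_sw_s)|\le2N^{-1/20}\qquad\text{on }(-\infty,A].
\]
Suppose also that either
\begin{enumerate}
\item (P1) holds and $w=v$, or
\item (P2) holds and $|v_s(y)-\pi^2y|\le C'$ for $0\le y\le A$ and $t-A\le s<t$.
\end{enumerate}
Then $w_t\le\eta$ on $(-\infty,y_0]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $A\to\infty$ and $N\to\infty$. Shift time so that $t=0$. Since $w\le v\le(K+1)e^y$, the points where $w_0>\eta$ stay in a bounded set. On bounded sets, each $v_s$ and $w_s$ is within $o(1)$ of a uniformly Lipschitz function, because $k$ is Lipschitz. Along a subsequence, they converge locally uniformly for every $s\le0$, and each $G_s$ converges weakly-$*$ in $L^\infty$.

The equations pass to the limit, with $P$ in place of $Q$. So does \eqref{env}, by the continuity of $g^\pm$. At times $s\le-1$, we obtain an ancient solution $e^{-y}v$ with a steep neutral fraction $e^{-y}w$. In the first case, the solution is itself steep. In the second, it is a translate of a critical front. Either way $w_{-1}=0$ in the limit, so $w_0=0$, which is a contradiction.
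\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
The claims involve only time $t$. Moving the origin to the right by $M$ only changes the constants. We may therefore work in a slow frame with $b_t\le0$. By \eqref{bdef}, we then have $o_0\ge C_0$, and $X_s\le-C_0$ for all $s\le t$. We show by induction on $s\le t$ that
\begin{equation}\label{induct}
v_s\le B_A\qquad\text{on }(-\infty,\ell+r].
\end{equation}

If \eqref{induct} holds up to time $s$, then together with \eqref{crude} it gives $u_{s'}(o_{s'}+y)\le(K+2)e^{-y/2}$ for all $y$ and $s'\le s$. By \eqref{Gsum}, we get $|G_s-1|\le C'e^{-y/2}$, with $C'$ independent of $A$ and $C_0$. We choose the constants in the following order.
\begin{itemize}
\item Take $y_0$ from Lemma \ref{super} for this $C'$.
\item Take $A$ from Lemma \ref{compact} for the constants $3$, $y_0$, and $1$.
\item Take $C_0$ so large that $(K+1)e^{rA-C_0}\le1$, and that the bound in Lemma \ref{interior} with $a=C_0$ is at most $\ell/2A$.
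\end{itemize}

For $s\le A$, the function $v_s$ vanishes beyond $rA-C_0$, so \eqref{induct} holds. Now assume it up to time $s\ge A$, and consider $v_{s+1}$. On $[\ell,\ell+r]$, the bound follows from Lemma \ref{interior}. On $[y_0,\ell]$, it follows from \eqref{noise} and Lemma \ref{super}. On $(-\infty,y_0]$, it follows from the first case of Lemma \ref{compact}, because $B_A\le3$ on $(-\infty,A]$.

This proves \eqref{induct} and the bound on $|G_t-1|$. The bounds on $v_t$ follow from \eqref{induct}, Lemma \ref{interior}, and \eqref{crude}. The last claim follows by multiplying these bounds when $y\ge0$, and from $v_t\le(K+1)e^y$ when $y<0$.
\end{proof}

\section{Moment estimates and relaxation}\label{momsec}

From now on we assume (P1). Our test functions are $O(Le^{|y|/2})$ on $(-\infty,-L]$, and $v_t\le(K+1)e^y$ for $t<\T$. This half-line therefore contributes $O(e^{-L/3})$ to every integral, and we omit it from the estimates.

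\subsection{Eigenfunctions and the mass near the tip}

\begin{lemma}\label{eigen}
Let $0<\omega\le C/L$. There is $\alpha=\alpha(\omega)=O(L^{-2})$ such that, for every $y_1$, the function $e^{\alpha y}\sin(\omega(y-y_1))$ is an eigenfunction of $Q^*$ with eigenvalue $\exp(\bar\eps-\sigma^2\omega^2/2+O(L^{-4}))$.
\end{lemma}

\begin{proof}
For small complex $z$, we have $Q^*e^{zy}=e^{\chi(z)}e^{zy}$, where $\chi(z)=\bar\eps+\bar\eps z+\sigma^2z^2/2+O(z^3)$ has real Taylor coefficients. For $z=\alpha+i\omega$, we get $\omega^{-1}\operatorname{Im}\chi(z)=\sigma^2\alpha+O(L^{-2}+\alpha^2)$. This vanishes for some $\alpha=O(L^{-2})$. For that $\alpha$, we have $\operatorname{Re}z^3=O(L^{-4})$, which gives the stated value of $\chi(z)$.
\end{proof}

Fix a frame, a number $M\ge0$, and a starting time before $\T$ at which $b_t\le M+C_0$, and hence $X_t\le M$. Let $\tau$ be the first later time at which $X_t>M$ or $t=\T$. Before $\tau$, we have $b_t\le M+C_0$, so Proposition \ref{barrier} and \eqref{crude} apply. Up to and including $\tau$, the function $v_t$ vanishes beyond $L+M+3r$. Unnumbered constants may now depend on $M$. Put $V_t=\ip{e^{(y-L)/2}}{v_t}$.

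\begin{lemma}\label{tip}
There is an adapted process $\tilde Y$ with $Y_t/4\le\tilde Y_t\le Y_t$ for $t\le\tau$, and
\[
\E[\tilde Y_{t+1}\,|\,\F_t]\le\tilde Y_t-\eps Y_t-C^{-1}V_t+CL^{-3}\qquad\text{on }\{t<\tau\}.
\]
\end{lemma}

\begin{proof}
Let $\varphi:\R\to[1/2,1]$ be smooth with bounded derivatives, and equal to $\cos(5\pi(x-1))$ on $[0.95,1.05]$. Let $\tilde Y_t=\ip f{v_t}$, where
\[
f(y)=\varphi(y/L)-\tfrac14e^{(y-L-M-3r)/2}.
\]
On $[0.96L,1.04L]$, Taylor's formula gives $(Q^*-1)\varphi(\cdot/L)=(\bar\eps-25\eps)\varphi(\cdot/L)+O(L^{-3})\le-\eps$. Elsewhere this expression is $O(L^{-2})$. Since $\E e^{\zeta/2}>1$, on the support of $v_t$ we have
\[
Q^*f-f\le-\eps-C^{-1}e^{(y-L)/2}+CL^{-2}\one_{y\le0.96L}.
\]
By \eqref{crude}, we have $\ip{\one_{y\le0.96L}}{v_t}\le C/L$. By Proposition \ref{barrier}, we have $\ip{Q^*f}{(G_t-1)v_t}=O(L^{-3})$. The lemma now follows from \eqref{moments}.
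\end{proof}

\subsection{The first prepared generation}

\begin{proof}[Proof of Proposition \ref{start}]
Use the slow frame with $o_0=0$. Since $X_0\to-\infty$, we may start at time zero with $M=0$. Let $t_0=\tau$. We first show that $t_0\le L^{5/2}$ on $\{\T>L^4\}$.

Let $y_1=8\log L$. Let $f$ be the eigenfunction of Lemma \ref{eigen} with $\omega=4\pi/L$, and let $f_+=f\one_{[y_1,y_1+L/4]}$. Within distance $r$ of this interval we have $f_+\ge f$, so $Q^*f_+\ge\exp(4\eps+O(L^{-4}))f_+$. For $t<t_0$, we have $G_t\ge1-CL^{-4}$ on $[y_1,\infty)$. By \eqref{noise},
\begin{equation}\label{grow}
\int f_+v_{t+1}\ge e^{3\eps}\int f_+v_t-LN^{-1/20}.
\end{equation}
Let $t'=\lceil\log^2L\rceil$. By \eqref{A}, we have $G_t\ge e^{-Ct'}$ for $t\le t'$, so
\[
v_{t'}\ge e^{-Ct'^2}Q^{t'}v_0-2t'N^{-1/20}.
\]
The central limit theorem gives $\int f_+Q^{t'}v_0\ge1/(CL)$, and hence $\int f_+v_{t'}\ge\exp(-\log^5L)$. From time $t'$ until $t_0$, this integral grows by a factor of at least $e^{2\eps}$ per generation, by \eqref{grow}. It is at most $CL^3$ before $t_0$, by \eqref{crude}. Hence $t_0\le L^{5/2}$.

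Since $Y_0=O(L^{-3})$, Lemma \ref{tip} and optional stopping give $Y_{t_0}\to0$ in probability. Move the origin to the right, to $X_{t_0}$. This decreases $Y_{t_0}$, and now $b_{t_0}=C_0$. By Proposition \ref{barrier}, there is $\delta_0>0$, depending only on the model, such that
\begin{equation}\label{half}
\text{if $t<\T$ and $b_t\le X_t+C_0$, then $(-\infty,X_t+\delta_0L]$ contributes at most $\tfrac12$ to \eqref{Xdef}.}
\end{equation}
On $[\delta_0L,L]$, the functions $L-y$ and $L\sin(\pi y/L)$ are comparable. So with probability tending to one, $1/C\le Z_{t_0}\le2$. By \eqref{shift}, the point $x_0=X_{t_0}+\log Z_{t_0}$ has the required properties, for a suitable constant $C_1\ge C_0+1$.
\end{proof}

\subsection{Relaxation}

We now adopt the setting of Proposition \ref{step}. We relabel $t_0$ as time $0$, and use the fast frame with $o_0=x_0$. Fix $M\ge C_1$, and define $\tau$ as above. Lemma \ref{tip} gives $\E[\tilde Y_{t+1};t+1<\tau]\le(1-\eps)\E[\tilde Y_t;t<\tau]+CL^{-3}$. Since $Y_0\to0$, we obtain, uniformly in $0\le t'\le t\le L^3$,
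\begin{equation}\label{YV}
\E[Y_t;t<\tau]=o(1),\qquad \E\sum_{t'\le s<t\wedge\tau}(L^{-2}Y_s+V_s)\le C(t-t')L^{-3}+o(1).
\end{equation}

For a fixed integer $i\ge1$, define the Fourier modes
\[
F^{i,j}_t=\Big\langle\frac{2L}\pi e^{\alpha(i\pi/L)(y-L)}\sin\Big(\frac{i\pi y}L\Big),\,v^j_t\Big\rangle .
\]
The test function is bounded by $C\min(|y|,|L-y|)$. By \eqref{moments}, \eqref{crude}, Lemma \ref{eigen}, and Proposition \ref{barrier}, on $\{t<\tau\}$ we have $|F^{i,j}_t|\le C$ and
\begin{equation}\label{modes}
\E[F^{i,j}_{t+1}\,|\,\F_t]=e^{-(i^2-1)\eps}F^{i,j}_t+O(L^{-3}),\qquad \mathrm{Var}(F^{i,j}_{t+1}\,|\,\F_t)\le CV_t .
\end{equation}
Dropping the exponential factor and restricting the integral to $[0,L]$ changes $F^{i,j}_t$ by $O(Y_t)+o(1)$. In particular, $F^{1,j}_t=Z^j_t+O(Y_t)+o(1)$. So \eqref{YV} and \eqref{modes} give
\begin{equation}\label{Zclose}
\E[\,|\bZ_t-p|\,;t<\tau]\le C\sqrt\theta+o(1)\qquad\text{for }t\le n.
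\end{equation}

\begin{lemma}\label{relax}
Assume (P2) if $q\ge2$. There is a constant $C_2$, not depending on $M$, such that for every $\eta>0$, uniformly in $L^{5/2}\le t\le L^3$,
\[
\P\big(t<\tau,\ Z_t\ge1/2,\ \text{and generation $t$ is not $\eta$-settled at }o_t+\log Z_t\big)\to0.
\]
\end{lemma}

\begin{proof}
Put $s_i=t-\lfloor2^{-i}L^{5/2}\rfloor$ for $0\le i\le3$. Each gap between these times is much longer than $1/\eps$.

\emph{Step 1: the modes.} By \eqref{YV}, Lemma \ref{tip}, and the maximal inequality for supermartingales, $\max_{s_0\le s\le t}Y_s$ tends to zero in probability on $\{t<\tau\}$. By \eqref{YV}, \eqref{modes}, and Doob's inequality, so does the largest modulus of the partial sums of $F^{i,j}_{s+1}-e^{-(i^2-1)\eps}F^{i,j}_s$ from time $s_0$. We sum by parts and discard an event of vanishing probability. We may then assume that, uniformly in $s_1\le s\le t$,
\[
Y_s\to0,\qquad F^{1,j}_s-Z^j_t\to0,\qquad F^{i,j}_s\to0\quad\text{for each }i\ge2.
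\]
The rest of the proof is deterministic. We have $1/2\le Z_t\le C$, and we put $p_j=Z^j_t/Z_t$ within this proof.

\emph{Step 2: weak convergence.} Consider the positive measure $(2/\pi L)\sin(\pi x)\,v^j_s(Lx)\,dx$ on $[0,1]$. Its integral against $\sin(i\pi x)/\sin(\pi x)$ is $F^{i,j}_s+o(1)$. These functions span the polynomials in $\cos(\pi x)$, which are dense in $C([0,1])$. So the difference between this measure and $2Z^j_t\sin^2(\pi x)\,dx$ tends weakly to zero, uniformly in $s_1\le s\le t$.

The function $(1-x)/\sin(\pi x)$ extends continuously to $(0,1]$. By Proposition \ref{barrier}, the interval $[0,\delta L]$ contributes at most $C\delta^2+o(1)$ to $\ip{L-y}{v_s}$. Hence
\[
\ip{(L-y)\one_{[0,L]}}{v_s}=Z_t\int_0^1\pi(1-x)\sin(\pi x)\,dx+o(1)=Z_t+o(1).
\]
Since $Y_s\to0$, equation \eqref{Xdef} gives $X_s=\log Z_t+o(1)$.

We now move the frame by $\log Z_t$. By \eqref{bdef}, we have $b_s\le C_0+1$ for $s_2\le s\le t$. With \eqref{shift}, this shows that generation $t$ is $o(1)$-prepared, with frequencies $p_j+o(1)$. From time $s_2$ on, the constants in Proposition \ref{barrier} do not depend on $M$. Let $y_0$ be given by Lemma \ref{super} for the constant in the bound on $|G_s-1|$.

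\emph{Step 3: pointwise convergence near $\ell$.} In the new frame, $v^j_s(Lx)/L-\pi p_j\sin(\pi x)$ tends weakly to zero on compact subsets of $(0,1)$. On $[\ell/2,3\ell/2]$, we have $v_s\le CL$ and $|v^j_{s+1}-Qv^j_s|\le L^{-10}$. Let $n'=\lfloor\delta L^2\rfloor$. Stopping the walk when it leaves $[-\ell/3,\ell/3]$ gives, for $y\in[\ell,\ell+r]$ and $s\ge s_2$,
\[
v^j_s(y)=\E\big[v^j_{s-n'}(y-W_{n'});\,|W_{n'}|\le\ell/3\big]+O(\delta L),
\]
where the expectation is over the walk. By the local limit theorem, the density of $W_{n'}/L$ converges uniformly to a centered Gaussian density of variance $\delta\sigma^2$. Letting $N\to\infty$ and then $\delta\to0$, we get
\begin{equation}\label{edge}
v^j_s(y)=p_j\pi L\sin(\pi y/L)+o(L)\qquad\text{uniformly for }\ell\le y\le\ell+r,\ s_2\le s\le t.
\end{equation}

\emph{Step 4: proof of \eqref{S2}.} Let $\bar v(y)=\pi L\sin(\pi y/L)$ and $d_s=|v_s-\bar v|$. Since $Q\bar v=\bar v+O(L^{-2})$, equation \eqref{noise} and Proposition \ref{barrier} give
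\[
d_{s+1}\le Qd_s+C(e^{-y/3}+L^{-2})\qquad\text{on }[y_0,\ell].
\]
Also, $d_s\le C(1+y)$ on $[0,\ell+r]$. Fix $A$, and let $a_s=C_2/4+C_2A(1-\eps)^{s-s_2}$. If $C_2$ is large, independently of $A$, then $d_s\le a_sB_A$ on $[0,\ell+r]$, by induction from time $s_2$. Indeed, this is immediate at time $s_2$ and on $[0,y_0]$. It follows from Lemma \ref{super} on $[y_0,\ell]$, and from \eqref{edge} on $[\ell,\ell+r]$.

For $s\ge s_3$, we have $a_s\le C_2/2$, so $d_s\le C_2+C_2y/2A$. Since $A$ is arbitrary, \eqref{S2} holds for all $s_3\le s\le t$ and every fixed $\eta$.

\emph{Step 5: proof of \eqref{S3}.} There is nothing to prove if $q=1$. Otherwise, fix $j$ and $\eta'>0$, and now let $d_s=|v^j_s-p_jv_s|\le v_s$. For $s\ge s_3$, put $w_s=d_s$ on $(\ell,\infty)$. On $(-\infty,\ell]$, put $w_{s_3}=v_{s_3}$ and
\[
w_{s+1}=\min\big\{v_{s+1},\ Q(G_sw_s)+2N^{-1/20}\big\}.
\]
By \eqref{noise} and induction, $d_s\le w_s\le v_s$, and $|w_{s+1}-Q(G_sw_s)|\le2N^{-1/20}$ on $(-\infty,\ell]$.

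Let $C'$ be such that $v_s\le C'$ on $(-\infty,y_0]$ and $v_s\le C'(1+y_+)$ on $(-\infty,\ell+r]$. Take $A$ from Lemma \ref{compact} for the constants $6C'+C_2+1$, $y_0$, and $\eta'$. Let $a_s=\eta'+2C'A(1-\eps)^{s-s_3}$. We claim that $w_s\le a_sB_A$ on $(-\infty,\ell+r]$.

The claim holds at time $s_3$. The induction step follows from \eqref{edge} on $(\ell,\ell+r]$, and from Lemma \ref{super} on $[y_0,\ell]$. On $(-\infty,y_0]$, it is immediate if $a_{s+1}\ge C'$. If $a_{s+1}<C'$, then $s-s_3\ge A$, and $a_{s'}\le2C'$ at the preceding $A$ times $s'$. At those times $w_{s'}\le6C'$ on $(-\infty,A]$. By Step 4, the second case of Lemma \ref{compact} applies and gives $w_{s+1}\le\eta'\le a_{s+1}B_A$.

This proves the claim. Since $a_t\le2\eta'$, we get $d_t\le4\eta'(1+y_+)$ on $(-\infty,\ell]$, and \eqref{S3} follows.
\end{proof}

\section{Small time steps}\label{stepsec}

We keep the frame and the stopping time $\tau$ of the last subsection. Unnumbered constants may depend on $M$ and on the Laplace parameters $\lambda$, but not on $\theta$. The symbol $o(1)$ refers to $N\to\infty$ with all of these fixed.

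\subsection{A test function}

For $\lambda>0$, put $a=\log(\kappa/2\lambda)$ and $z=y-L-a$. With $\omega=\pi/(L+a)$, define
\[
s(y)=\omega^{-1}e^{\alpha(\omega)z}\sin(\omega y),\qquad f_\lambda(y)=e^{-a}\big(\kappa s(y)+\varrho(z)\big).
\]
All of the following estimates are uniform on $[-L,L+M+3r]$. We have
\begin{equation}\label{sz}
s(y)=-z+O(L^{-2}(1+|z|)^3),
\end{equation}
so $e^{y-L}f_\lambda(y)$ is close to $\psi(z)$ near the tip. Since $\kappa e^{-a}=2\lambda$, we also have
\begin{equation}\label{fprop}
f_\lambda(y)=\frac{2\lambda L}\pi\sin\Big(\frac{\pi y}L\Big)+O(1),\qquad f_\lambda(y)\to2\lambda y\ \text{ locally uniformly.}
\end{equation}

\begin{lemma}\label{test}
Let $\bar\varrho(z)=e^{z/2}+\sup_{z'\le z+r}|\varrho(z')|$. Then
\[
e^{L-y}\big(1-\exp(-e^{y-L}Q^*f_\lambda)\big)=(1+\gamma aL^{-3})f_\lambda+O\big(L^{-3}+L^{-2}\bar\varrho(z)\big).
\]
\end{lemma}

\begin{proof}
Let $\Phi(x)=e^{-x}-1+x$, and put
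\[
x_1=e^z(\kappa Q^*s+Q^*\varrho),\qquad x_2=e^z(-\kappa z+P^*\varrho).
\]
Equation \eqref{waveeq} says that $P^*\varrho-\varrho=e^{-z}\Phi(x_2)$. So $e^a$ times the left side in the lemma equals
\[
e^{-z}(x_1-\Phi(x_1))=\kappa Q^*s+\varrho+(Q^*-P^*)\varrho+e^{-z}\big(\Phi(x_2)-\Phi(x_1)\big).
\]
We have $\eps-\sigma^2\omega^2/2=\gamma aL^{-3}+O(L^{-4})$, so Lemma \ref{eigen} gives $Q^*s=(1+\gamma aL^{-3})s+O(L^{-3})$. Because $\zeta$ has a Lipschitz density, $(Q^*-P^*)\varrho=O(L^{-2}\bar\varrho(z))$. Finally, $|x_1|+|x_2|\le C(1+|z|)e^z$, and \eqref{sz} gives $|x_1-x_2|\le CL^{-2}(1+|z|)^3e^z$. Since $\Phi'(x)=O(|x|)$ on bounded sets, the last term is $O(L^{-2}e^{z/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

\paragraph{The Laplace transform.} Fix $\lambda\in(0,\infty)^q$, let $a_j=\log(\kappa/2\lambda_j)$, and put
\[
S_t=\sum_j\ip{f_{\lambda_j}}{v^j_t},\qquad I^j_t=\int y\,(G_t(y)-1)\,v^j_t(y)\,dy,\qquad I_t=\sum_jI^j_t .
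\]
For $t<\tau$, we have $|I^j_t|\le C$ by Proposition \ref{barrier}, and \eqref{fprop} gives
\begin{equation}\label{SZ}
S_t=\lambda\cdot\bZ_t+O(Y_t)+o(1).
\end{equation}

We apply \eqref{laplace} and Lemma \ref{test}, writing $G_t=1+(G_t-1)$. The term with $G_t-1$ is handled by \eqref{fprop} and the bound $|G_t-1|v_t\le Ce^{-|y|/3}$. On $\{t<\tau\}$, we obtain $\E[e^{-S_{t+1}}|\F_t]=e^{-S_t-\delta_t}$, where
\[
\delta_t=L^{-3}\sum_j\lambda_j\big(\gamma a_jZ^j_t+2I^j_t\big)+o(L^{-3})+O\Big(L^{-3}Y_t+L^{-2}\sum_j\ip{\bar\varrho(y-L-a_j)}{v_t}\Big).
\]
Because $\bar\varrho(-\infty)=0$, the last sum is at most $\eta Y_t+C_\eta V_t$ for every $\eta>0$. By \eqref{YV}, the error terms summed over $t<n\wedge\tau$ tend to zero in $L^1$. Also, $\delta_t^2\le CL^{-4}$. Summing over $t$ and using \eqref{SZ} gives
\begin{equation}\label{sum}
\E e^{-S_{n\wedge\tau}}=e^{-\lambda\cdot p}-L^{-3}\sum_{t<n}\E\Big[e^{-\lambda\cdot\bZ_t}\sum_j\lambda_j\big(\gamma a_jZ^j_t+2I^j_t\big);\,t<\tau\Big]+o(1).
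\end{equation}

Suppose that $Z_t\in[1/2,2]$ and that generation $t$ is $o(1)$-settled at $o_t+\log Z_t$. Then $b_t\le C_1+1$, so $|I_t|\le C_3$ for a constant $C_3$ that does not depend on $M$. Moreover, $I^j_t=(Z^j_t/Z_t)I_t+o(1)$, by \eqref{S3} and dominated convergence. In all cases, let $\bar I_t$ be $I_t$ truncated to $[-C_3,C_3]$. Lemma \ref{relax} and \eqref{Zclose} turn \eqref{sum} into
\begin{equation}\label{main}
\E e^{-S_{n\wedge\tau}}=e^{-\lambda\cdot p}\Big(1-L^{-3}\sum_{t<n}\sum_j\lambda_jp_j\,\E\big[\gamma a_j+2\bar I_t;\,t<\tau\big]\Big)+O(\theta^{3/2})+o(1).
\end{equation}

We also need a bound at the time $\tau$ itself. Each $f_{\lambda_j}$ is nonnegative on $[1,L+M+3r]$, so $S_\tau\ge-o(1)$ if $\tau<\T$. By \eqref{laplace}, we have $\E[e^{-2S_{t+1}}|\F_t]\le C$ on $\{t<\tau\}$. The Cauchy--Schwarz inequality and \eqref{Trare} then give $\E[e^{-S_\tau};\tau=\T\le n]=o(1)$. We may therefore ignore the event $\{\tau=\T\le n\}$.

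\paragraph{The probability of stopping.} We show that there is a constant $C_4$, not depending on $M$, such that for large $M$,
\begin{equation}\label{exit}
\P(\tau\le n)\le C_4Me^{-M}\theta+O(\theta^{3/2})+o(1).
\end{equation}
Here we ignore the types. Let $S$ correspond to $\lambda=\kappa e^{-M}/2<1$, for which $a=M$, and let $S'$ correspond to the parameter $1$.

If $\tau<\T$, then $X_\tau>M$ and $b_\tau\le X_\tau+C_0$. By \eqref{half} and the monotonicity of $\Omega$,
\[
N\int_{y\ge\delta_0L}\Omega(z)\,u_\tau(o_\tau+y)\,dy\ge\frac12.
\]
On $[\delta_0L,L+M+3r]$, we have $e^{y-L}f_\lambda(y)\ge3c_1\Omega(z)$, for some $c_1\in(0,1/2)$ depending only on $\delta_0$ and $\psi$. For $|z|\le\sqrt L$ this follows from \eqref{sz} and Lemma \ref{wave}, and for the other values of $z$ the term $\kappa s$ dominates. Hence $S_\tau\ge c_1$.

Now let
\[
\Xi_t=(1-e^{-S_t})-\lambda e^{1-\lambda}(1-e^{-S'_t}),\qquad \xi(x)=(1-e^{-\lambda x})-\lambda e^{1-\lambda}(1-e^{-x}).
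\]
The function $\xi$ is minimal at $x=1$, and $\xi(1)\le\xi(0)=0$. On $\{\tau>n\}$, equation \eqref{SZ} gives $\Xi_n\ge\xi(1)-CY_n-o(1)$. On $\{\tau\le n\}$, we have $\Xi_\tau\ge1-e^{-c_1}-e\lambda\ge c_1/2$ for large $M$. Therefore
\[
\frac{c_1}2\,\P(\tau\le n)\le\E\,\Xi_{n\wedge\tau}-\xi(1)+o(1).
\]
Applying \eqref{main} to $S$ and to $S'$ gives \eqref{exit}.

\paragraph{Identification of the limit.} Let $\hat Z=\bZ_n$ on $\{\tau>n\}$, and $\hat Z=p$ otherwise. Put
\[
\beta'=\gamma\log(\kappa/2)+\frac2n\sum_{t<n}\E\bar I_t .
\]
This number is bounded by a constant of the model. Combining \eqref{SZ}, \eqref{main}, and \eqref{exit} gives
\begin{equation}\label{final}
\limsup_{N\to\infty}\Big|\frac{\E e^{-\lambda\cdot(\hat Z-p)}-1}\theta-\sum_jp_j\lambda_j(\gamma\log\lambda_j-\beta')\Big|\le C_\lambda Me^{-M}+C_{\lambda,M}\sqrt\theta .
\end{equation}
We let $M=M(\theta)\to\infty$ so slowly as $\theta\to0$ that the right side vanishes for every rational $\lambda$, and that $\limsup_N\P(\tau\le n)=o(\theta)$.

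Differentiating twice in $\lambda$ shows that, for some constant $c_2$,
\[
\int_0^\infty\big(e^{-\lambda s}-1+\lambda\log(1+s)\big)\frac{ds}{s^2}=\lambda\log\lambda+c_2\lambda .
\]
Put $\beta=\beta'+\gamma c_2$. For a bounded continuous function $H$ on $\R^q$ that is $C^2$ near the simplex, let
\[
\mathcal GH(p)=\gamma\sum_jp_j\int_0^\infty\big[H(p+se_j)-H(p)-\log(1+s)\,\partial_jH(p)\big]\frac{ds}{s^2}+\beta\,p\cdot\nabla H(p).
\]
We claim that, uniformly over the sequences of histories,
\begin{equation}\label{gen}
\lim_{\theta\to0}\limsup_{N\to\infty}\big|\theta^{-1}\E[H(\hat Z)-H(p)]-\mathcal GH(p)\big|=0.
\end{equation}

If this failed, it would fail along a sequence with $\theta\to0$ and $N\to\infty$ on which $p$ and $\beta$ converge, and on which the expression in \eqref{final} tends to zero for every rational $\lambda$. By convexity, the same is then true for every $\lambda\in(0,\infty)^q$. Consider the compound Poisson law whose L\'evy measure is $\theta^{-1}$ times the law of $\hat Z-p$. Its Laplace transform converges on $(0,\infty)^q$ to that of the infinitely divisible probability law whose drift and L\'evy measure appear in $\mathcal G$. Exponential tilting and the continuity theorem give vague convergence, and hence weak convergence.

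By the convergence criterion for infinitely divisible laws \cite[Theorem 8.7]{sato}, the L\'evy measures then converge weakly outside every neighborhood of zero whose boundary has limiting measure zero. In addition, the truncated means converge, and the second moments of the small jumps are asymptotically negligible. Taylor's formula now gives \eqref{gen} along the sequence, which is a contradiction.

Write $|z|_1=\sum_jz_j$. Apply \eqref{gen} to a function $H\ge0$ that equals $1$ when $|z|_1\le1/2$ and $0$ when $|z|_1\ge3/4$. This gives $\limsup_N\P(\tau>n,\,Z_n<1/2)=o(\theta)$.

Let $\Delta=\log Z_n$. Let $E$ be the event that $\tau>n$, $Z_n\ge1/2$, and generation $n$ is $\eta_N'$-settled at $o_n+\Delta$. If $\eta_N'\to0$ slowly enough, Lemma \ref{relax} gives $\limsup_N\P(E^c)=o(\theta)$. On $E$, we have $p'=\bZ_n/Z_n+o(1)$ by \eqref{shift}. Finally, apply \eqref{gen} to a function $H$ that equals $f(\log|z|_1,z/|z|_1)$ when $|z|_1\ge1/2$. Since $p\cdot\nabla H(p)=\partial_xf(0,p)$, we have $\mathcal GH(p)=\A f(p)+\beta\,\partial_xf(0,p)$. This proves parts 1 and 2 of the proposition.

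\paragraph{The drift under (U).} Suppose generation $t$ is $o(1)$-settled at $o_t+\log Z_t$. By \eqref{S2} and the compactness argument of Lemma \ref{compact}, every limit of the population seen from this point is a critical front translated by $\log\pi^2$. Under (U), the limit is unique, and since $g^-=g^+$, the function $G_t$ converges pointwise as well. Call the limits $v_*$ and $G_*$. By dominated convergence, for $Z_t\in[1/2,2]$,
\[
I_t=Z_t\int(y+\log Z_t)(G_*(y)-1)\,v_*(y)\,dy+o(1).
\]
By Lemma \ref{relax}, \eqref{Zclose}, and \eqref{exit}, the number $\beta$ therefore converges, as $N\to\infty$ and then $\theta\to0$, to
\[
\beta_*=\gamma\log(\kappa/2)+\gamma c_2+2\int y\,(G_*(y)-1)\,v_*(y)\,dy .
\]
Replacing $\beta$ by $\beta_*$ changes the estimate in part 2 by $o(\theta)$. This completes the proof of Proposition \ref{step}. \qed

\end{document}
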